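\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{^{\mathrm T}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Ex}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbf{Pr}\left[#1\right]}

\title{Solving Totally Unimodular and Well-Conditioned LPs\\ with Two Shadow Vertex Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the shadow vertex algorithm solves linear programs with $n$ variables and the $\delta$-distance property with $\tilde O(n^{5/2}/\delta)$ pivots in expectation, Phase~1 included. The best previous bounds, due to Dadush and H\"ahnle, are $\tilde O(n^3/\delta)$ for Phase~2 and $\tilde O(mn^3/\delta)$ for Phase~1, where $m$ is the number of constraints. For totally unimodular linear programs we reduce the number of pivots in Phase~2 from $O(n^4\log n)$ to $O(n^3)$, and to $O(n^2\log n)$ for polynomially bounded integer objectives.

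The same analysis bounds the diameter by $\tilde O(n^{3/2}/\delta)$ for polytopes and by $O(n^2\log n)$ for totally unimodular polyhedra. The latter bound is optimal up to the logarithm. A family of polytopes with $\delta=\Theta(n^{-1/2})$ shows that the exponent $3/2$ is optimal for the diameter and that the exponent $5/2$ is optimal for our algorithm.
\end{abstract}

\section{Introduction}

The shadow vertex algorithm is the pivot rule behind the average-case and the smoothed analysis of the simplex method~\cite{Borgwardt,ST}. Brunsch, Gro{\ss}wendt, and R\"oglin~\cite{BGR} proved that it also performs well in the worst case if the constraint matrix is well-conditioned. Their variant needs $O\big(\frac{mn^3}{\delta^2}\log\frac1\delta\big)$ pivots in expectation. Dadush and H\"ahnle~\cite{DH} lowered this to $O\big(\frac{n^3}{\delta}\log\frac n\delta\big)$, which to our knowledge is the best bound so far. In this article we improve it by a polynomial factor and determine how far the method can go.

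We consider the linear program $\max\{c\T x\mid x\in P\}$, where $c\neq0$, $P=\{x\in\RR^n\mid Ax\le b\}$, and $A=[a_1,\ldots,a_m]\T$ has rank $n\ge2$. A \emph{basis} is a set of $n$ indices of linearly independent rows.

\begin{definition}\label{def:delta}
A matrix $A$ with rows of length~$1$ has the \emph{$\delta$-distance property} if, for every set of rows, each row outside their span has distance at least $\delta$ from this span.
\end{definition}

\begin{theorem}\label{thm:delta}
Let $A$ have the $\delta$-distance property. Given a basic feasible solution, the randomized shadow vertex algorithm of Section~\ref{sec:algorithm} solves the linear program with
\[
 O\Big(\frac{n^{5/2}\sqrt{\log m}}{\delta}\,\log\frac2\delta\Big)
\]
pivots in expectation. If no feasible solution is given, the bound grows by a factor of $O(\log(2m/n))$.
\end{theorem}

The algorithm does not need to know $\delta$, and a pivot takes $O(mn)$ arithmetic operations. The factor $\sqrt{\log m}$ can be replaced by $\sqrt n$, so the bound is never worse than that of~\cite{DH}. Moreover, for $n\ge4$ the matrix has at most $\pi n^4/\delta$ pairwise non-parallel rows (by~\cite{DEPRS} and Lemma~\ref{lem:parameters}). Hence $\log m=O(\log(n/\delta))$ once redundant parallel constraints are deleted.

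For integer matrices it is better not to pass through $\delta$. Let $\kappa=\kappa(A)\ge1$ be the largest absolute value of a coefficient that occurs when a row of $A$ is written in terms of a basis. This is the \emph{circuit imbalance} of $A\T$~\cite{ENV}. If $A$ is integral and all its sub-determinants are at most $\Delta$ in absolute value, then $\kappa\le\Delta$.

\begin{theorem}\label{thm:kappa}
Given a basic feasible solution, the algorithm solves the linear program with $O(n^3\kappa\log(2\kappa))$ pivots in expectation. If $A$ and $c$ are integral, the expected number of pivots is also $O(n^2\Delta\log(n\Delta\|c\|_1))$. If no feasible solution is given, it is $O(n^3\kappa\log(2\kappa)\log(2m/n))$.

These bounds assume that one can draw a uniform random point from the convex hull of the origin and the rows. With Gaussian random numbers only, they hold with an additional factor of $O(\sqrt{\log m})$.
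\end{theorem}

The analysis also yields short paths.

\begin{theorem}\label{thm:diameter}
The diameter of $P$ is $O(n^2\kappa\log(n\kappa))$. If $P$ is bounded and $A$ has the $\delta$-distance property, then the diameter is
$O\big(\frac{n^{3/2}\sqrt{\log m}}{\delta}\log\frac n\delta\big)$.
If $P$ is non-degenerate, the algorithm finds a path of this expected length between any two given vertices.
\end{theorem}

In particular, totally unimodular polyhedra have diameter $O(n^2\log n)$. This is optimal up to the logarithm: Balinski~\cite{Balinski} showed that $p\times q$ dual transportation polyhedra, which are totally unimodular and have dimension $p+q-1$, can have diameter $(p-1)(q-1)$. Every vertex of such a polyhedron is the unique optimum for an integer objective with $\|c\|_1\le2n$, namely the sum of the rows of a basis. So for $\Delta=1$ no method that follows the edges of $P$ can improve the second bound of Theorem~\ref{thm:kappa} by more than a logarithmic factor.

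Our last result shows that the powers of $n$ in the bounds with $\delta$ are correct as well.

\begin{theorem}\label{thm:lower}
For infinitely many $n$ there are an objective $c$ and a non-degenerate polytope in $\RR^n$ with $O(n^2)$ constraints and the $\delta$-distance property for $\delta=1/\sqrt{2n}$ such that
\begin{enumerate}
\item the diameter is $\Omega(n^2)=\Omega(n^{3/2}/\delta)$, and
\item the algorithm of Theorem~\ref{thm:delta} performs $\Omega(n^3)=\Omega(n^{5/2}/\delta)$ pivots with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Regular polygons show that the dependence on $1/\delta$ cannot be sublinear. What we do not settle is whether some other natural pivot rule needs only $\tilde O(n^{3/2}/\delta)$ pivots for \emph{every} real objective; see Section~\ref{sec:conclusions}.

\subsection{Related Work}

\paragraph{Shadow vertex simplex algorithm}
The rule maintains an optimal vertex while the objective moves along a line. The visited vertices project to the boundary of a two-dimensional shadow of $P$. Shadows spanned by one fixed and one random objective were used by Kelner and Spielman~\cite{KS} and by Bach and Huiberts~\cite{BH}, in both cases with randomly perturbed constraints. Black and Criado~\cite{BC} proved a bound of $O(n^2/\delta)$ for shadows in which both objectives are random.

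\paragraph{Well-conditioned linear programs}
Dyer and Frieze~\cite{DF} gave a polynomial simplex algorithm for totally unimodular programs. Bonifas et al.~\cite{BDEHN} bounded the diameter in terms of $n$ and $\Delta$, and Brunsch and R\"oglin~\cite{BR} introduced $\delta$ and found short paths constructively. The algorithms of Eisenbrand and Vempala~\cite{EV}, of~\cite{BGR}, and of~\cite{DH} all optimize a perturbed objective, identify one facet of the optimum, and recurse on this facet. The following table compares the bounds, with constant factors omitted.
\begin{center}\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|lll}
 & \cite{BR,BGR} & \cite{DH} & this article\\\hline
Phase~2, $\delta$ & $\frac{mn^3}{\delta^2}\log\frac1\delta$ & $\frac{n^3}{\delta}\log\frac n\delta$ & $\frac{n^{5/2}}{\delta}\sqrt{\log m}\log\frac2\delta$\\
Phase~1, $\delta$ & $\frac{m^5}{\delta^2}\log\frac1\delta$ & $\frac{mn^3}{\delta}\log\frac n\delta$ & $\frac{n^{5/2}}{\delta}\log^{3/2}m\,\log\frac2\delta$\\
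Phase~2, $\Delta$ & $mn^5\Delta^4\log(2\Delta)$ & $n^4\Delta^2\log(n\Delta)$ & $n^3\Delta\log(2\Delta)$\\
Phase~1, $\Delta$ & $m^6\Delta^4\log(2\Delta)$ & $n^5\Delta^2\log(n\Delta)$ & $n^3\Delta\log(2\Delta)\log m$\\
polytope diameter, $\delta$ & $\frac{mn^2}{\delta^2}$ & $\frac{n^2}{\delta}\log\frac n\delta$ & $\frac{n^{3/2}}{\delta}\sqrt{\log m}\log\frac n\delta$\\
diameter, $\Delta$ & $mn^4\Delta^4$ & $n^3\Delta^2\log(n\Delta)$ & $n^2\Delta\log(n\Delta)$
\end{tabular}
\end{center}

\paragraph{Network flows and circuit walks}
For network flow problems there are specialized strongly polynomial pivot rules~\cite{OPT,Orlin97}, which rely on the underlying graph. Natura~\cite{Natura} proved a strongly polynomial bound on the circuit diameter of arbitrary polyhedra. Circuit walks may leave the edges of $P$, so this result does not bound the number of pivots.

\subsection{Our Contribution}

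The closest earlier work is that of Dadush and H\"ahnle~\cite{DH}, and we use two of their ideas. They route the path through a large random objective $Z$. They also count pivots as crossings of walls of the normal fan and charge each wall to the measure of an adjacent cone, a charging that goes back to~\cite{BDEHN}. We add the following.

First, we adapt the distribution of $Z$ to the matrix. The density in~\cite{DH} is smooth in every direction, but smoothness is needed only along the rows of $A$. Using this saves a factor of about $\sqrt n$ in terms of $\delta$ and a factor of $n\Delta$ in terms of $\Delta$.

Second, we do not recurse on facets. We follow the single ray $Z+tc$ to its end and show that each coordinate of the optimal dual solution causes pivots only for a limited range of $t$. This combines a standard proximity estimate~\cite{CGST,EV,DH} with an accounting that is similar in spirit to Orlin's analysis of capacity scaling~\cite{Orlin93}.

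Third, the count can be restricted to any subfamily of cones. Together with Seidel's backward analysis~\cite{Seidel}, this removes the factor $m$ from Phase~1.

Finally, the lower bound starts from the staircase structure of dual transportation polyhedra (cf.~\cite{Balinski}). We make it bounded by reflections and force the algorithm to traverse it $\Omega(n)$ times.

\subsection{Outline and Notation}

We write $[m]=\{1,\ldots,m\}$ and $\|\cdot\|$ for the Euclidean norm. For a basis $B$, let $A_B$ be the corresponding submatrix and $x_B=A_B^{-1}b_B$. The basis is \emph{feasible} if $x_B\in P$. For $i\in B$ let $g_{B,i}$ be the vector with $a_i\T g_{B,i}=1$ and $a_k\T g_{B,i}=0$ for all $k\in B\setminus\{i\}$. Then $u=\sum_{i\in B}(g_{B,i}\T u)\,a_i$ for every $u\in\RR^n$. We define the norm
\[
 \|u\|_A=\max\{|g_{B,i}\T u| : B\text{ a basis},\ i\in B\},\qquad\text{so that}\qquad \kappa=\max_{j\in[m]}\|a_j\|_A .
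\]

Let $C_B=\cone\{a_i\mid i\in B\}$ and $\Sigma=\cone\{a_1,\ldots,a_m\}$. We assume that $P$ is non-degenerate, that is, exactly $n$ constraints are tight at every vertex. If $P\neq\emptyset$, the cones $C_B$ of the feasible bases then cover $\Sigma$ and have disjoint interiors. For $u\in\Sigma$ the dual program $\min\{b\T y\mid A\T y=u,\ y\ge0\}$ has a unique solution $y(u)$. If $B$ is feasible and $u\in C_B$, then $y_i(u)=g_{B,i}\T u$ for $i\in B$ and $y_i(u)=0$ otherwise.

We also assume $c\in\Sigma$ and, whenever $Z$ is Gaussian, $\Sigma=\RR^n$. Both hold if $P$ is bounded. Appendix~\ref{app:assumptions} justifies all assumptions.

Section~\ref{sec:algorithm} describes the algorithm and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:phase1} treats Phase~1, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Appendix~\ref{app:parameters} relates the parameters $\delta$, $\Delta$, and $\kappa$.

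\section{Algorithm}\label{sec:algorithm}

The algorithm draws one random objective $Z$. It walks from the given vertex to the vertex that is optimal for $Z$, and from there to the optimum.

\subsection{Choosing the Random Objective}

The analysis needs $Z$ to be short, and it needs the density of $Z$ not to drop too quickly along the rows.

\begin{definition}\label{def:regular}
A random vector $Z$ with density $f$ is \emph{$(\rho,\phi)$-regular} if there is a probability density $\hat f$ on $\RR^n$ such that every $z$ with $f(z)>0$ satisfies $z\in\Sigma$, $\|z\|_A\le\rho$, and
\[
 f(z)\le\phi\int_0^\infty\hat f(z+sa_i)\,ds\qquad\text{for all }i\in[m].
\]
\end{definition}

\begin{lemma}\label{lem:uniform}
Let $Q=\conv\{0,a_1,\ldots,a_m\}$. A uniform random point of $nQ$ is $(n\kappa,e)$-regular.
\end{lemma}
\begin{proof}
Every $z\in nQ$ lies in $\Sigma$ and satisfies $\|z\|_A\le n\kappa$. Let $\hat f$ be the uniform density on $(n+1)Q$. For $z\in nQ$ and $s\in[0,1]$ we have $z+sa_i\in nQ+Q=(n+1)Q$. Hence $f(z)=(1+1/n)^n\hat f(z+sa_i)$. Integrating over $s\in[0,1]$ proves the claim.
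\end{proof}

\begin{lemma}\label{lem:gauss}
Suppose that $\Sigma=\RR^n$, that $\|a_i\|\le1$ for all $i$, and that $\|u\|_A\le\gamma\|u\|$ for all $u$. Let $\tau=\min\{\sqrt{2\ln(4m)},2\sqrt n\}$. For a standard Gaussian vector $Z$, the event
\[
 \|Z\|\le2\sqrt n\quad\text{and}\quad a_i\T Z\le\tau\ \text{ for all }i\in[m]
\]
has probability at least $1/2$. Conditioned on this event, $Z$ is $(2\gamma\sqrt n,\,4(1+\tau))$-regular.
\end{lemma}
\begin{proof}
By Markov's inequality, $\Prob{\|Z\|^2>4n}\le1/4$. By a union bound, the probability that $a_i\T Z>\sqrt{2\ln(4m)}$ for some $i$ is at most $1/4$. Since also $a_i\T Z\le\|Z\|$, the first claim follows.

Let $\hat f$ be the unconditioned Gaussian density, so that $f\le2\hat f$. If $f(z)>0$, then $\|z\|_A\le2\gamma\sqrt n$, and for $s\in[0,1]$
\[
 \hat f(z+sa_i)=\hat f(z)\,e^{-sa_i\T z-s^2\|a_i\|^2/2}\ge\hat f(z)\,e^{-(1+\tau)s}.
\]
It remains to note that $\int_0^1e^{-(1+\tau)s}ds\ge\frac1{2(1+\tau)}$.
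\end{proof}

We use three choices of $Z$.
\begin{enumerate}
\item[(a)] If $A$ has the $\delta$-distance property, Lemma~\ref{lem:gauss} applies with $\gamma=1/\delta$ (Lemma~\ref{lem:parameters}). This gives $\rho\phi=O(\sqrt{n\log m}/\delta)$. The event in the lemma can be tested without knowing $\delta$.
\item[(b)] Lemma~\ref{lem:uniform} gives $\rho\phi=O(n\kappa)$.
\item[(c)] Khachiyan's rounding algorithm~\cite{Khachiyan} uses $O(mn^2\log m)$ arithmetic operations to find weights $\pi_i\ge0$ with sum~$1$ such that $H=\sum_i\pi_ia_ia_i\T$ satisfies $a_i\T H^{-1}a_i\le2n$ for all~$i$. Write $2nH=LL\T$ and change coordinates so that the rows become $L^{-1}a_i$. This affects neither $\kappa$ nor the graph of $P$. The new rows have length at most~$1$, and $g=g_{B,k}$ becomes $L\T g$, where
\[
 \|L\T g\|^2=2n\sum_i\pi_i(a_i\T g)^2\le2n\kappa^2 .
\]
So Lemma~\ref{lem:gauss} applies with $\gamma=\kappa\sqrt{2n}$ and gives $\rho\phi=O(n\kappa\sqrt{\log m})$.
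\end{enumerate}

\subsection{The Shadow Vertex Method}

\begin{algorithm}[ht]
\caption{Shadow Vertex Algorithm}\label{alg}
\begin{algorithmic}[1]
\STATE Draw a $(\rho,\phi)$-regular vector $Z$. Set $d=\sum_{i\in B_0}a_i$, where $B_0$ is the given feasible basis.
\STATE Starting from $B_0$, maintain an optimal basis for $d+\theta Z$ while $\theta$ grows from $0$ to $\infty$.\label{step:first}
\STATE Maintain an optimal basis for $Z+tc$ while $t$ grows from $0$ to $\infty$.\label{step:second}
\STATE Output the final basis.
\end{algorithmic}
\end{algorithm}

Consider Step~\ref{step:second} at a basis $B$. If $g_{B,i}\T c\ge0$ for all $i\in B$, then $B$ is optimal for $c$ and the algorithm stops. Otherwise, $t$ grows until one of the coordinates $g_{B,i}\T(Z+tc)$ drops to zero. The algorithm then moves along the edge with direction $-g_{B,i}$ to the next vertex. Step~\ref{step:first} works in the same way. It traverses the path of the ray $Z+td$ backwards, with $t=1/\theta$.

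With probability one, neither ray meets a cone spanned by $n-2$ rows, and $Z$ lies in no hyperplane spanned by rows. The leaving index is then always unique, and both rays stay in the interior of $\Sigma$.

\subsection{Running Time}

We maintain $A_B^{-1}$ and the tableau $AA_B^{-1}$. They are set up with $O(mn^2)$ arithmetic operations and updated with $O(mn)$ operations per pivot. As in~\cite{DH}, we work with real arithmetic and exact samples. We do not analyze the number of random bits.

\section{Analysis of the Shadow Vertex Algorithm}\label{sec:analysis}

Throughout this section, $Z$ is $(\rho,\phi)$-regular with densities $f$ and $\hat f$, and $c\in\Sigma\setminus\{0\}$ is an arbitrary fixed vector.

\begin{definition}
A \emph{crossing} of the ray $z+tc$ is a triple $(B,i,t)$ of a feasible basis $B$, an index $i\in B$, and a real $t>0$ such that
\[
 z+tc\in\cone\{a_k\mid k\in B\setminus\{i\}\}\qquad\text{and}\qquad g_{B,i}\T c<0 .
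\]
Its \emph{speed} is $|g_{B,i}\T c|$.
\end{definition}

Almost surely, the pivots along $Z+tc$ are exactly the crossings. The next lemma reduces counting them to bounding their speed.

\begin{lemma}\label{lem:count}
Let $\mathcal B$ be a set of feasible bases and let $\omega\colon(0,\infty)\to[0,\infty)$ be measurable. Suppose that, whenever $f(z)>0$, every crossing $(B,i,t)$ of $z+tc$ with $B\in\mathcal B$ has speed at most $\omega(t)$. Let $Y$ have density $\hat f$. Then the expected number of crossings of $Z+tc$ with $B\in\mathcal B$ is at most
\[
 n\phi\int_0^\infty\omega(t)\cdot\mathbf{Pr}\Big[Y+tc\in\bigcup_{B\in\mathcal B}C_B\Big]\,dt .
\]
\end{lemma}
\begin{proof}
Fix $B\in\mathcal B$ and $i\in B$ with $g_{B,i}\T c<0$. For $\eta\in\RR^{B\setminus\{i\}}$ let $u_\eta=\sum_k\eta_ka_k$. The linear map $(\eta,t)\mapsto z=u_\eta-tc$ is a bijection onto $\RR^n$, and its determinant has absolute value $|\det A_B|\cdot|g_{B,i}\T c|$. The ray from $z$ has at most one crossing with this $B$ and $i$, and it has one if and only if $\eta\ge0$ and $t>0$. The probability of such a crossing is therefore
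\begin{align*}
 &|\det A_B|\int_0^\infty\!\!\int_{\eta\ge0}|g_{B,i}\T c|\;f(u_\eta-tc)\,d\eta\,dt\\
 &\qquad\le\phi\int_0^\infty\omega(t)\;|\det A_B|\int_{\eta\ge0}\int_0^\infty\hat f(u_\eta+sa_i-tc)\,ds\,d\eta\,dt\\
 &\qquad=\phi\int_0^\infty\omega(t)\cdot\Prob{Y+tc\in C_B}\,dt .
\end{align*}
The inequality uses the speed bound and Definition~\ref{def:regular} at the points where $f$ is positive. The equation holds because $(\eta,s)\mapsto u_\eta+sa_i$ maps the non-negative orthant onto $C_B$, with a determinant of absolute value $|\det A_B|$. Now we sum over the at most $n$ indices $i$ and over $B\in\mathcal B$. The claim follows because the cones $C_B$ have disjoint interiors.
\end{proof}

To bound the speed we use the following form of the proximity estimates in~\cite{CGST,EV,DH}.

\begin{lemma}\label{lem:lipschitz}
For all $u,u'\in\Sigma$ and $j\in[m]$ we have $|y_j(u)-y_j(u')|\le\|u-u'\|_A$.
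\end{lemma}
\begin{proof}
The segment from $u$ to $u'$ lies in $\Sigma$. It splits into finitely many pieces, each contained in the cone $C_B$ of a feasible basis. On such a piece $y_j$ is either zero or the linear function given by $g_{B,j}$. So $y_j$ changes by at most the $\|\cdot\|_A$-length of the piece. These lengths add up to $\|u-u'\|_A$.
\end{proof}

\begin{lemma}\label{lem:speed}
Let $\lambda=y(c)$ and $\|z\|_A\le\rho$. Every crossing $(B,i,t)$ of $z+tc$ satisfies
\[
 |g_{B,i}\T c|\le\frac\rho t\qquad\text{and}\qquad|g_{B,i}\T c|\le\kappa\sum_{j:\ t\lambda_j\le\rho}\lambda_j .
\]
\end{lemma}
\begin{proof}
The first bound follows from $g_{B,i}\T(z+tc)=0$. For the second bound, consider an index $j$ with $t\lambda_j>\rho$. Lemma~\ref{lem:lipschitz} yields
\[
 y_j(z+tc)\ge y_j(tc)-\|z\|_A\ge t\lambda_j-\rho>0 .
\]
The vector $y(z+tc)$ is supported on $B\setminus\{i\}$. Hence $j\in B\setminus\{i\}$ and $g_{B,i}\T a_j=0$. Each remaining term of $g_{B,i}\T c=\sum_j\lambda_j\,g_{B,i}\T a_j$ has absolute value at most $\kappa\lambda_j$.
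\end{proof}

\begin{theorem}\label{thm:shadow}
Let $\lambda_{\min}$ be the smallest positive entry of $\lambda=y(c)$. The expected number of pivots along the ray $Z+tc$ is at most
\[
 n\rho\phi\cdot\min\Big\{n(1+\ln\kappa),\ 1+\ln\frac{\|c\|_A}{\lambda_{\min}}\Big\}.
\]
\end{theorem}
\begin{proof}
For $\mu\ge\nu>0$ let $\omega_{\mu,\nu}(t)=\min\{\mu,\rho/t\}$ if $t\le\rho/\nu$, and let $\omega_{\mu,\nu}(t)=0$ otherwise. Then
\begin{equation}\label{eq:integral}
 \int_0^\infty\omega_{\mu,\nu}(t)\,dt=\int_0^{\rho/\mu}\mu\,dt+\int_{\rho/\mu}^{\rho/\nu}\frac\rho t\,dt=\rho\Big(1+\ln\frac\mu\nu\Big).
\end{equation}
We apply Lemma~\ref{lem:count} to the set of all feasible bases and bound the probability by~$1$.

By Lemma~\ref{lem:speed} and the subadditivity of $x\mapsto\min\{x,\rho/t\}$, we may take $\omega=\sum_{j:\lambda_j>0}\omega_{\kappa\lambda_j,\lambda_j}$. This sum has at most $n$ terms, each with integral $\rho(1+\ln\kappa)$. This proves the first bound.

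The speed never exceeds $\|c\|_A$, and $\|c\|_A\ge\lambda_{\min}$. By Lemma~\ref{lem:speed} there is no crossing with $t>\rho/\lambda_{\min}$. So we may also take $\omega=\omega_{\|c\|_A,\lambda_{\min}}$, which proves the second bound.
\end{proof}

For the vector $d$ of Algorithm~\ref{alg}, all positive entries of $y(d)$ equal~$1$, and $\|d\|_A\le n\kappa$. Hence the expected number of pivots in Step~\ref{step:first} is at most
\begin{equation}\label{eq:start}
 n\rho\phi\,(1+\ln(n\kappa)).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:delta} and~\ref{thm:kappa} for a given basic feasible solution]
By Theorem~\ref{thm:shadow} and~\eqref{eq:start}, Algorithm~\ref{alg} makes $O(n^2\rho\phi\log(2\kappa))$ pivots in expectation. Choice~(a) and $\kappa\le1/\delta$ give Theorem~\ref{thm:delta}. Choices~(b) and~(c) give the first bound of Theorem~\ref{thm:kappa}.

If $A$ and $c$ are integral, Lemma~\ref{lem:parameters} yields $\kappa\le\Delta$ and $\|c\|_A/\lambda_{\min}\le\Delta^2\|c\|_1$. The second bound of Theorem~\ref{thm:shadow} and~\eqref{eq:start} then give $O(n\rho\phi\log(n\Delta\|c\|_1))$ pivots.
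\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
By Appendix~\ref{app:assumptions} we may assume that $P$ is non-degenerate. Let $B_0$ and $B_1$ be the bases of two vertices. Run Algorithm~\ref{alg} with $c=\sum_{i\in B_1}a_i$. It ends at $B_1$, and~\eqref{eq:start} bounds both of its steps. Choice~(b), which does not require $P$ to be bounded, gives the first claim. Choice~(a) gives the second.
\end{proof}

Only feasible bases occur in this section. So for polytopes it suffices that the feasible bases have the $\delta$-distance property, which is the local assumption of~\cite{DH}.

\section{Finding a Basic Feasible Solution}\label{sec:phase1}

Choose any basis $B_0$ and start from the parallelepiped
\[
 P_\emptyset=\{x\mid-M\le a_i\T x\le b_i\text{ for all }i\in B_0\},
\]
where $M$ is a large symbolic number (see Appendix~\ref{app:assumptions}). For $U\subseteq[m]\setminus B_0$ let $P_U$ arise from $P_\emptyset$ by adding the constraints in $U$. Denote its dual solutions by $y^U(\cdot)$. We draw $Z$ once, for the system of all these constraints. Section~\ref{sec:analysis} then applies to every non-empty $P_U$ with the same $\|\cdot\|_A$, $\kappa$, $\rho$, and $\phi$.

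The vertex of $P_\emptyset$ that is optimal for $Z$ can be read off from the signs of the $g_{B_0,i}\T Z$. We insert the other constraints in a uniformly random order, independent of $Z$, and maintain the optimal vertex for $Z$.

Suppose that $j$ is inserted into $P_{U\setminus\{j\}}$. If the current vertex satisfies constraint $j$, nothing is done. Otherwise we follow the ray $Z-ta_j$ on $P_{U\setminus\{j\}}$ until a crossing $(B,i,t)$ leads to a vertex that satisfies it. The edge of this pivot meets the hyperplane $a_j\T x=b_j$ in a vertex of $P_U$ with basis $(B\setminus\{i\})\cup\{j\}$. This vertex is optimal for $Z$ because $Z\in ta_j+\cone\{a_k\mid k\in B\setminus\{i\}\}$. If there is no such crossing, even the minimizer of $a_j\T x$ violates constraint $j$, and the linear program is infeasible.

Let $T(U,j)$ be the number of pivots of this insertion. Each of them leaves a vertex that violates constraint~$j$.

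\begin{lemma}\label{lem:violated}
Let $P_U\ne\emptyset$, $j\in U$, and $t>0$. Let $B$ be a feasible basis of $P_{U\setminus\{j\}}$ with $a_j\T x_B>b_j$. If $u-ta_j\in C_B$, then $y^U_j(u)\ge t$.
\end{lemma}
\begin{proof}
Let $x^\star$ maximize $u\T x$ over $P_U$, let $y=y^U(u)$, and let $v=a_j\T x_B-b_j>0$. The point $x_B$ satisfies all constraints of $P_U$ except $j$. Therefore
\[
 u\T x_B=\sum_ky_k\,a_k\T x_B\le\sum_ky_kb_k+y_jv=u\T x^\star+y_jv .
\]
On the other hand, $x_B$ maximizes $(u-ta_j)\T x$ over $P_{U\setminus\{j\}}$, which contains $x^\star$. Hence $u\T(x_B-x^\star)\ge t\,a_j\T(x_B-x^\star)\ge tv$. Together, $y_jv\ge tv$.
\end{proof}

\begin{lemma}\label{lem:backward}
If $P_U\ne\emptyset$, then $\sum_{j\in U}\Ex{T(U,j)}\le n\rho\phi(1+\ln\kappa)\cdot\min\{n,|U|\}$.
\end{lemma}
\begin{proof}
Fix $j\in U$. We apply Lemma~\ref{lem:count} to $P_{U\setminus\{j\}}$ and $c=-a_j$, where $\mathcal B$ consists of the feasible bases whose vertices violate constraint $j$.

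Let $f(z)>0$. A crossing $(B,i,t)$ has speed at most $\min\{\kappa,\rho/t\}$. If $B\in\mathcal B$, then Lemma~\ref{lem:violated} gives $t\le y_j^U(z)\le\|z\|_A\le\rho$. So we may take $\omega=\omega_{\kappa,1}$. Again by Lemma~\ref{lem:violated}, the event $Y-ta_j\in\bigcup_{B\in\mathcal B}C_B$ implies $y_j^U(Y)>0$. With~\eqref{eq:integral} we obtain
\[
 \Ex{T(U,j)}\le n\rho\phi(1+\ln\kappa)\cdot\Prob{y_j^U(Y)>0}.
\]
The claim follows because $y^U(Y)$ has at most $n$ positive entries.
\end{proof}

\begin{proof}[Proof of the remaining claims of Theorems~\ref{thm:delta} and~\ref{thm:kappa}]
Condition on the set $U$ of the first $k$ constraints in the order. The $k$th constraint is uniformly distributed on $U$. If $P_U\neq\emptyset$, then by Lemma~\ref{lem:backward} its insertion takes at most $n\rho\phi(1+\ln\kappa)\min\{n,k\}/k$ pivots in expectation. Moreover, $\sum_{k=1}^m\min\{n,k\}/k\le n(1+\ln(m/n))$.

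At most one insertion ends with an empty polytope. Which one it is depends on the order but not on $Z$. So by Theorem~\ref{thm:shadow} it takes at most $n^2\rho\phi(1+\ln\kappa)$ pivots in expectation.

If the program is feasible, we end at the optimal vertex for $Z$ and continue with Step~\ref{step:second} of Algorithm~\ref{alg}. The total is $O(n^2\rho\phi\log(2\kappa)\log(2m/n))$, and choices (a)--(c) give the stated bounds.
\end{proof}

\section{A Lower Bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. The polytope contains a grid of constraints that takes $\Omega(n^2)$ pivots to move from one extreme state to the other. The state is controlled by the difference of two variables $p$ and $q$. The random objective pushes both variables down, while the components of $c$ raise them in turns.

\subsection{The Polytope}

Let $k\ge3$, $\ell=k+1$, and $M=3\ell^3$. There are $n=11k+2$ variables: $p$ and $q$, the variables $x_i,x_i',v_i$ for $i\in[k]$, and the variables $w_i,w_i'$ for $i\in[4k]$. For $i,j\in[k]$ we abbreviate
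\[
 \alpha_0=p,\quad\alpha_i=|x_i|-M,\quad\alpha_\ell=q,\qquad\beta_0=-p,\quad\beta_j=|x_j'|-M,\quad\beta_\ell=-q-\ell^2 .
\]
The polytope $P$ is defined by $q\ge0$, $p\le\ell^3$, and
\begin{align}
 &\alpha_i+\beta_j\le-ij&&(0\le i,j\le\ell),\label{eq:grid}\\
 &|w_i|+p\le M,\qquad|w_i'|+q\le M&&(i\in[4k]),\nonumber\\
 &0\le v_s\le\min\{\sigma_s,\lceil s/2\rceil\ell^2\}&&(s\in[k]),\nonumber
\end{align}
where $\sigma_s$ stands for $p$ if $s$ is odd and for $q$ if $s$ is even. Each condition is written as at most four linear inequalities.

We call the pairs $(i,j)$ in~\eqref{eq:grid} \emph{cells}. The cells $(0,0)$ and $(\ell,\ell)$ hold identically with equality and contribute no row. The cells $(\ell,0)$ and $(0,\ell)$ say that $0\le p-q\le\ell^2$. Thus $(p,q)$ ranges over
\[
 D=\{(p,q)\mid0\le q\le p\le\min\{q+\ell^2,\ell^3\}\}.
\]
Let $P'$ be a non-degenerate polytope obtained from $P$ by a sufficiently small increase of the right-hand sides. Every feasible basis of $P'$ is feasible for $P$.

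\begin{lemma}
After normalization, the rows have the $\delta$-distance property for $\delta=1/\sqrt{2n}$.
\end{lemma}
\begin{proof}
Every row has at most two non-zero entries, and these are $\pm1$. The orthogonal complement of a set of rows is thus given by equations of the form $g_r=\pm g_s$ and $g_r=0$. So it is spanned by vectors with entries in $\{0,\pm1\}$. If a row $a$ is not in the span of the set, then $a\T g$ is a non-zero integer for one of these vectors $g$. The distance of $a/\|a\|$ from the span is therefore at least $1/(\|a\|\|g\|)\ge1/\sqrt{2n}$.
\end{proof}

The cells of a feasible basis $B$ are those of which $B$ contains an inequality. They satisfy~\eqref{eq:grid} with equality at the corresponding vertex of $P$. We call $B$ \emph{left} if all its cells $(i,j)$ with $i\in[k]$ or $j\in[k]$ have the form $(i,0)$ or $(\ell,j)$. We call it \emph{right} if they all have the form $(i,\ell)$ or $(0,j)$.

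\begin{lemma}\label{lem:sweep}
Every path in $P'$ between a left and a right basis has at least $k^2$ edges.
\end{lemma}
\begin{proof}
A feasible basis cannot have cells $(i,j)$ and $(i',j')$ with $i<i'$ and $j>j'$. Otherwise
\[
 -ij-i'j'=(\alpha_i+\beta_{j'})+(\alpha_{i'}+\beta_j)\le-ij'-i'j,
\]
which means $(i'-i)(j-j')\le0$, a contradiction.

Fix $(i,j)\in[k]^2$ and consider a feasible basis without this cell. The variables $x_i$ and $x_j'$ must occur in the basis, so it has cells $(i,j')$ and $(i',j)$. For any two such cells, the first paragraph shows that $j'<j$ if and only if $i'>i$. Hence there are two types of such bases. In the first type, all these cells satisfy $j'<j$ and $i'>i$. In the second type, they all satisfy $j'>j$ and $i'<i$.

Left bases are of the first type and right bases are of the second. Bases of different types differ in at least two inequalities, so they are not adjacent. Consequently, some basis on the path has the cell $(i,j)$. The first basis has no cell in $[k]^2$, and each pivot adds at most one.
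\end{proof}

\subsection{The Objective}

Let $c$ have the coefficient $(5n)^{-2s}$ at $v_s$ and the coefficient $0$ at all other variables. Let $t_r=(5n)^{2r+1}$. Denote by $W$ and $W'$ the sums of the absolute values of the coordinates of $Z$ at the variables $w_i$ and $w_i'$, respectively. Let $S$ be $1$ plus the corresponding sum over the other $3k+2$ variables.

\begin{lemma}\label{lem:oscillate}
Suppose that $\|Z\|\le2\sqrt n$, that no coordinate of $Z$ is zero, and that $W,W'>S$. For $2\le r\le k$, every optimal basis of $P'$ for $Z+t_rc$ is left if $r$ is even and right if $r$ is odd.
\end{lemma}
\begin{proof}
Such a basis is also optimal for $P$, so we study the optimal solutions in $P$. Let $u_s$ be the coefficient of $v_s$ in $Z+t_rc$. For $s\le r$ we have
\[
 u_s\ge5n-2\sqrt n>2n+1\ge\|Z\|_1+1=W+W'+S .
\]
For fixed $(p,q)\in D$, the optimal value over the other variables is
\[
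 \Phi(p,q)=-Wp-W'q+\sum_{s\le r}u_s\min\{\sigma_s,\lceil s/2\rceil\ell^2\}+\Psi(p,q).
\]
Here $\Psi$ collects the constant $M(W+W')$, the objective terms of $p$ and $q$, the contributions of the $v_s$ with $s>r$, and the optimal contribution of the $x_i$ and $x_j'$.

We claim that $\Psi$ changes by at most $S\varepsilon$ if $p$ and $q$ each change by at most $\varepsilon\le\ell^3$ within $D$. For the $v_s$ with $s>r$ we use $\sum_{s>r}(5n)^{2r+1-2s}\le1$. At an optimum, each $x_i$ and each $x_j'$ occurs in a cell that holds with equality. Since all $\alpha_i\le p\le\ell^3$ and all $\beta_j\le-p\le0$, this implies $|x_i|,|x_j'|\ge M-2\ell^3\ge\varepsilon$. Decreasing all these absolute values by $\varepsilon$ gives a feasible choice for the new $(p,q)$. The claim follows.

Let $p_r=\lceil r/2\rceil\ell^2$ and $q_r=\lfloor r/2\rfloor\ell^2$. Then $(p_r,q_r)\in D$. The function $\Phi-\Psi$ is the sum of a function of $p$ and a function of $q$. The first has slope greater than $S$ for $p<p_r$ and slope $-W<-S$ for $p>p_r$. The second behaves in the same way around $q_r$. Hence $(p_r,q_r)$ is the unique maximizer of $\Phi$.

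If $r$ is even, then $p=q$. The cells $(i,0)$ and $(\ell,j)$ give $\alpha_i\le p$ and $\beta_j\le-p-\ell j$ for $i,j\in[k]$. If all these bounds are attained, every other cell that involves some $x_i$ or $x_j'$ holds strictly. So they are attained at every optimum, and the basis is left.

If $r$ is odd, then $p=q+\ell^2$. The cells $(i,\ell)$ and $(0,j)$ give $\alpha_i\le p-i\ell$ and $\beta_j\le-p$. The same argument shows that the basis is right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a standard Gaussian vector, $W$ and $W'$ are sums of $4k$ independent terms, while $S-1$ is a sum of $3k+2$ terms with the same distribution. By the law of large numbers, $W,W'>S$ holds with probability $1-o(1)$. The conditioning in Lemma~\ref{lem:gauss} at most doubles the failure probability and guarantees $\|Z\|\le2\sqrt n$.

By Lemmas~\ref{lem:sweep} and~\ref{lem:oscillate}, Step~\ref{step:second} then makes at least $k^2$ pivots between $t_r$ and $t_{r+1}$ for each $r=2,\ldots,k-1$. These are $(k-2)k^2=\Omega(n^3)$ pivots in total. In particular, $P'$ has a left and a right basis, so its diameter is at least $k^2=\Omega(n^2)$.
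\end{proof}

\section{Conclusions}\label{sec:conclusions}

Two shadow vertex paths through one random objective solve a linear program with $\tilde O(n^{5/2}/\delta)$ pivots, and any two vertices of a polytope are joined by a path of length $\tilde O(n^{3/2}/\delta)$. Both exponents are attained at $\delta=\Theta(n^{-1/2})$. We do not claim that the bounds are tight for every pair of $n$ and $\delta$.

A factor of about $n$ separates the two bounds. By Theorem~\ref{thm:shadow}, it arises only if the optimal dual solution has entries of very different magnitudes. It also disappears if one first computes the optimum by another method and then applies Theorem~\ref{thm:diameter}. We have not been able to remove it with a pivot rule that has no such advance knowledge. Theorem~\ref{thm:lower} shows that this requires a different algorithm and not just a better analysis.

\begin{thebibliography}{99}\small
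\bibitem{BH} E. Bach and S. Huiberts. Optimal smoothed analysis of the simplex method. In \emph{Proc. FOCS}, 2025.
\bibitem{Balinski} M. L. Balinski. The Hirsch conjecture for dual transportation polyhedra. \emph{Math. Oper. Res.} 9, 1984.
\bibitem{BC} A. E. Black and F. Criado. Random shadows of fixed polytopes. arXiv:2406.06936, 2024.
\bibitem{BDEHN} N. Bonifas, M. Di Summa, F. Eisenbrand, N. H\"ahnle, and M. Niemeier. On sub-determinants and the diameter of polyhedra. \emph{Discrete Comput. Geom.} 52, 2014.
\bibitem{Borgwardt} K. H. Borgwardt. \emph{The Simplex Method: A Probabilistic Analysis}. Springer, 1987.
\bibitem{BGR} T. Brunsch, A. Gro{\ss}wendt, and H. R\"oglin. Solving totally unimodular LPs with the shadow vertex algorithm. In \emph{Proc. STACS}, 2015. arXiv:1412.5381.
\bibitem{BR} T. Brunsch and H. R\"oglin. Finding short paths on polytopes by the shadow vertex algorithm. In \emph{Proc. ICALP}, 2013.
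\bibitem{CGST} W. Cook, A. M. H. Gerards, A. Schrijver, and \'E. Tardos. Sensitivity theorems in integer linear programming. \emph{Math. Program.} 34, 1986.
\bibitem{DEPRS} D. Dadush, F. Eisenbrand, R. Pinchasi, T. Rothvoss, and N. Singer. Excluding a line minor via design matrices and column number bounds for the circuit imbalance measure. arXiv:2510.20301, 2025.
\bibitem{DH} D. Dadush and N. H\"ahnle. On the shadow simplex method for curved polyhedra. \emph{Discrete Comput. Geom.} 56, 2016. arXiv:1412.6705.
\bibitem{DF} M. Dyer and A. Frieze. Random walks, totally unimodular matrices, and a randomised dual simplex algorithm. \emph{Math. Program.} 64, 1994.
\bibitem{EV} F. Eisenbrand and S. Vempala. Geometric random edge. \emph{Math. Program.} 164, 2017.
\bibitem{ENV} F. Ekbatani, B. Natura, and L. A. V\'egh. Circuit imbalance measures and linear programming. arXiv:2108.03616, 2021.
\bibitem{KS} J. A. Kelner and D. A. Spielman. A randomized polynomial-time simplex algorithm for linear programming. In \emph{Proc. STOC}, 2006.
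\bibitem{Khachiyan} L. G. Khachiyan. Rounding of polytopes in the real number model of computation. \emph{Math. Oper. Res.} 21, 1996.
\bibitem{Natura} B. Natura. Circuit diameter of polyhedra is strongly polynomial. arXiv:2602.06958, 2026.
\bibitem{Orlin93} J. B. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.} 41, 1993.
\bibitem{Orlin97} J. B. Orlin. A polynomial time primal network simplex algorithm for minimum cost flows. \emph{Math. Program.} 78, 1997.
\bibitem{OPT} J. B. Orlin, S. A. Plotkin, and \'E. Tardos. Polynomial dual network simplex algorithms. \emph{Math. Program.} 60, 1993.
\bibitem{Seidel} R. Seidel. Small-dimensional linear programming and convex hulls made easy. \emph{Discrete Comput. Geom.} 6, 1991.
\bibitem{ST} D. A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51, 2004.
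\end{thebibliography}

\appendix

\section{The Parameters $\delta$, $\Delta$, and $\kappa$}\label{app:parameters}

\begin{lemma}\label{lem:parameters}\leavevmode
\begin{enumerate}
\item If $A$ has the $\delta$-distance property, then $\|u\|_A\le\|u\|/\delta$ for all $u$. In particular, $\kappa\le1/\delta$.
\item If $A$ is integral, then $\kappa\le\Delta$. If $c$ is integral as well, then $\|c\|_A\le\Delta\|c\|_1$, and every non-zero value $g_{B,i}\T c$ has absolute value at least $1/\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The distance of $a_i$ from the span of the other rows of $B$ is $1/\|g_{B,i}\|$. Hence $\|g_{B,i}\|\le1/\delta$, which proves the first claim.

By Cramer's rule, $g_{B,i}\T u$ is the determinant of $A_B$ with row $i$ replaced by $u\T$, divided by $\det A_B$. For integral $A$ we have $1\le|\det A_B|\le\Delta$. For $u=a_j$ the numerator is zero or, up to sign, a sub-determinant of $A$. For $u=c$ it is an integer of absolute value at most $\Delta\|c\|_1$, by Laplace expansion.
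\end{proof}

\section{Justification of Assumptions}\label{app:assumptions}

The reductions below are standard; compare~\cite{BGR,DH}.

\paragraph{Rank}
If $A$ has rank less than $n$, it can be completed to rank $n$ without changing $\delta$ or $\Delta$; see~\cite[Appendix~D.1]{BGR}. Alternatively, one can restrict $x$ to the row space of $A$, which preserves $\delta$ and $\kappa$. If $c$ is not in the row space, the program is infeasible or unbounded.

\paragraph{Boundedness}
For a basis $B_0$ we add the constraints $-a_i\T x\le M$ for $i\in B_0$, where $M$ is treated as sufficiently large. The polyhedron becomes bounded, keeps all its vertices, and is empty only if it was empty before. The new rows are negatives of old rows, so $\delta$, $\Delta$, $\kappa$, and $\|\cdot\|_A$ do not change. The vector $Z$ is drawn for the extended matrix, which has at most $2m$ rows.

If the final dual solution is positive on a new row, then the optimal value grows linearly in $M$, and the original program is unbounded. Otherwise the dual solution certifies that the final point is optimal for the original program. A feasible or optimal point can be turned into a feasible or optimal vertex of $P$ by at most $n$ line searches.

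If the program is known to be bounded, then $c\in\Sigma$. With choice~(b) and a given vertex, no constraints have to be added in this case, and the algorithm stays on the edges of $P$.

\paragraph{Degeneracy}
We add distinct powers of a symbolic small $\varepsilon>0$ to the right-hand sides. Then no $n+1$ of the bounding hyperplanes have a common point. If a feasible basis is given, its rows receive the highest powers, so that it stays feasible. An infeasible system stays infeasible for small $\varepsilon$, and the matrix is unchanged. Each slack involves only $O(n)$ powers of $\varepsilon$, so the lexicographic ratio test takes $O(mn)$ operations.

A feasible or optimal basis of the perturbed program is also feasible or optimal for the original one. Adjacent bases define equal or adjacent vertices of $P$. Every vertex of $P$ is defined by a feasible basis of the perturbed program, namely by an optimal basis for an objective in the interior of its normal cone. Hence the perturbation does not decrease the diameter.

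\end{document}
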